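# Degree bounds for reductive groups from their maximal tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected complex reductive group with maximal torus $T$, acting on a vector space $V$. We prove that $\mathbb C[V]^G$ is generated in degree polynomial in $\dim V$ and in the degree bound for $T$. This gives a bound exponential in the rank of $G$, whereas Derksen's bound is exponential in its dimension. As a consequence, the degree needed to generate the invariants of forms of degree $d\ge3$ in $n$ variables is $d^{\Theta(n)}$. The previous upper bound was $d^{O(n^2)}$. We also determine the growth rate for tensors and for PEPS tensor networks, and obtain a new bound for finite groups.

## 1. Introduction

Let $G$ be a complex reductive group, not necessarily connected, and let $V$ be a finite-dimensional rational representation. Put $R=\mathbb C[V]^G$ and $s=\dim R\le\dim V$. We assume $s\ge1$. The *null cone* is the common zero set of the homogeneous invariants of positive degree. Define:

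- $\beta(G,V)$, the least $D$ such that $R$ is generated in degree at most $D$;
- $\sigma(G,V)$, the least $D$ such that the homogeneous invariants of degrees $1,\dots,D$ define the null cone.

Clearly $\sigma\le\beta$. We use the same notation for compact groups, which have the same invariants as their Zariski closures.

### Previous results

The problem of bounding $\beta$ goes back to Hilbert. Noether proved $\beta\le|G|$ for finite groups. Popov [P] gave the first explicit bound for semisimple groups, and Wehlau [W] treated tori. To my knowledge, the best general bound is Derksen's [D]:
$$\beta\le\max\{2,\tfrac38s\sigma^2\},\qquad \sigma\le h^{\,t-\dim G}a^{\dim G}.$$
Here $G\subset\mathbb C^t$ is defined by equations of degree at most $h$, and acts by polynomials of degree at most $a$. For forms of degree $d$ in $n$ variables this gives $d^{O(n^2)}$.

Derksen and Makam proved lower bounds $2^{\Omega(n)}$ for 4-tuples of cubic forms and 9-tuples of 3-tensors [DM1], and later for 3-tuples and 5-tuples respectively [DM2]. This left the exponent undetermined between $n$ and $n^2$.

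The same gap occurs for tensor networks. Consider uniform PEPS of bond dimension $D$ in $m\ge2$ spatial dimensions. Acuaviva et al. [A+] showed that graphs with $e^{\tilde O(mD^2)}$ vertices suffice to test gauge equivalence, and that $e^{\Omega(mD)}$ vertices are necessary.

### New results

Fix a maximal compact subgroup $K\subset G$, and put $C=2\cdot10^5$.

**Theorem A.** *Let $M\ge1$ be an integer satisfying the following condition.*

$(*)$ *Every element of $K$ lies in a closed abelian subgroup $A\subset K$ with $\sigma(A,V)\le M$.*

*Then*
$$\sigma(G,V)\le Cs^4M^4,\qquad \beta(G,V)\le s\,\sigma(G,V)\le Cs^5M^4.$$

**Corollary B.**

1. *If $G$ is connected, with maximal torus $T$ of dimension $r$, then $\beta(G,V)\le Cs^5\sigma(T,V)^4$. If the weights of $V$ have Euclidean norm at most $a\ge1$ in some basis of the character lattice, then*
$$\beta(G,V)\le Cs^5(r+1)^4a^{4r}.$$
2. *Conversely, if $G$ is connected and $V$ contains two copies of the adjoint representation, then $\sigma(G,V)\ge\sigma(T,V)$.*
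3. *If $G$ is finite and all eigenvalues of its elements have order at most $M$, then $\beta(G,V)\le C(\dim V)^5M^4$.*

**Theorem C.**

1. *Let $n\ge2$, $d\ge3$ and $N=\binom{n+d-1}{d}$. For $\mathrm{SL}_n$ acting on forms of degree $d$,*
$$(d-1)^{n-1}\le\sigma\le\beta\le CN^5(n+1)^6d^{4n}.$$
*Thus $\log\beta=\Theta(n\log d)$, uniformly in $n$ and $d$.*
2. *For fixed $d\ge3$ and $(\mathrm{SL}_n)^d$ acting on $(\mathbb C^n)^{\otimes d}$, both $\sigma$ and $\beta$ are $2^{\Theta(n)}$.*
3. *For $m\ge2$, two uniform PEPS tensors that are not gauge equivalent give different states on a contraction graph with $e^{O(mD\log m)}$ vertices. For fixed $m$, this matches the lower bound of [A+].*

The exponents 4 and 5 in Theorem A are not claimed to be optimal.

### Method

Lysikov and Walter [LW] compare orbit closure intersection for two different groups by comparing invariants. They also use the Kempf–Ness theorem to pass between orbit closures and orbits of a compact group. Their aim is to construct complexity-theoretic reductions.

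We too use the Kempf–Ness theorem, to make a metric comparison between $G$ and its tori. Suppose a Kempf–Ness vector $v$ is nearly equivalent to $e^{2\pi i\theta}v$ under $K$. Then it is nearly equivalent to it under an abelian subgroup, and a low-degree invariant of that subgroup forces $\theta$ to be near a fraction with small denominator (§3).

Rounding to these fractions shows that no subvariety of $\operatorname{Proj}R$ is metrically thin. A systolic inequality then bounds the degree of every subvariety from below (§4). The Angehrn–Siu method converts these degree bounds into invariants (§5).

## 2. Setting and quoted results

Fix a $K$-invariant Hermitian product on $V$, linear in the first argument. Let $\Pi:V\to V/\!/G=\operatorname{Spec}R$ be the quotient map, and put
$$\mathcal M=\{v\in V:\langle\xi v,v\rangle=0\text{ for all }\xi\in\mathfrak g\}.$$

**(Q1) Kempf–Ness** [KN, S]. Each fibre of $\Pi$ meets $\mathcal M$ in exactly one $K$-orbit. For $v\in\mathcal M$, the orbit $Gv$ is closed and $G_v$ is the complexification of $K_v$.

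**(Q2) Luna** [Lu]. The conjugacy class of the stabilizer of the closed orbit partitions $V/\!/G$ into finitely many smooth locally closed strata. These are stable under scalars. For $v\in\mathcal M$, put $N_v=(\mathfrak gv)^\perp\cap V^{G_v}$, a linear space containing $v$. Then $\Pi$ maps a neighbourhood of $v$ in $N_v$ biholomorphically onto a neighbourhood of $\Pi(v)$ in its stratum.

For a compact metric space $Z$, the *Hausdorff content* $\mathrm{HC}_n(Z)$ is the infimum of $\sum r_j^n$ over countable covers by balls of radii $r_j$. The *width* $\mathrm{UR}_{n-1}(Z)$ is the infimum of those $r$ for which $Z$ has an open cover by sets contained in balls of radius $r$, no $n+1$ of which have a common point.

**(Q3) Nabutovsky** [N]. For every compact metric space $Z$,
$$\mathrm{UR}_{n-1}(Z)\le4n\,\mathrm{HC}_n(Z)^{1/n}.$$
This refines work of Gromov, Guth, Liokumovich–Lishak–Nabutovsky–Rotman and Papasoglu.

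**(Q4) Braun–Greb–Langlois–Moraga** [BGLM, Corollary 3]. The GIT quotient of a projective space by a linear action of a reductive group is of Fano type. That is, it carries an effective $\mathbb Q$-divisor $\Delta$ such that the pair $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is ample.

**(Q5) Angehrn–Siu, in Kollár's form** [AS; K, Theorem 6.4]. Let $(Y,\Delta)$ be a projective klt pair, $H$ an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor, and $y\in Y$ a closed point. Let $c_1,\dots,c_{\dim Y}>0$ satisfy $\sum_\nu\nu/c_\nu\le1$. Suppose that $H^\nu\cdot Z>c_\nu^\nu$ for every irreducible subvariety $Z\ni y$ of dimension $\nu\ge1$. Then there is an effective $\mathbb Q$-divisor $\Gamma\equiv H$ such that $y$ is an isolated point of the non-klt locus of $(Y,\Delta+\Gamma)$.

**(Q6) Briançon–Skoda** [LS]. If an ideal $J$ of a regular local ring has $s$ generators, then the integral closure of $J^s$ is contained in $J$.

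We also use Kawamata–Viehweg vanishing and multiplier ideals [La, Chapter 9], and Monge–Ampère measures of continuous plurisubharmonic functions [BT].

### The metric quotient

Write $\mathbb T=\mathbb R/\mathbb Z$ and $\mathbf e(t)=e^{2\pi it}$. Put
$$X=\{v\in\mathcal M:|v|=1\}/K,\qquad \operatorname{dist}(Kv,Kw)=\min_{g\in K}|gv-w|.$$
The circle $\mathbb T$ acts isometrically on $X$ by $\theta\cdot Kv=K\mathbf e(\theta)v$. Give $Y=X/\mathbb T$ the quotient metric.

By (Q1), the natural map $Y\to\operatorname{Proj}R$ is a continuous bijection, where the target has its complex topology. Since $Y$ is compact, this map is a homeomorphism. We identify the two spaces.

Fix a positive integer $k$, divisible by $1,\dots,M$, such that $R_k$ generates $\bigoplus_jR_{jk}$. A basis of $R_k$ gives a vector-valued map $\Phi$ that embeds $Y$ in a projective space. It satisfies
$$\Phi(\theta\cdot p)=\mathbf e(k\theta)\Phi(p)\qquad(p\in X).$$
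Let $\mathcal L$ be the hyperplane bundle of this embedding. For an irreducible closed subvariety $Z\subset Y$ of dimension $\nu$, define
$$\deg Z=k^{-\nu}\,(\mathcal L^\nu\cdot Z).$$
This is a positive rational number. None of our estimates depends on $k$.

Condition $(*)$ is assumed throughout §§3–5.

## 3. Rounding approximate symmetries

Let $F\subset\mathbb T$ be the set of elements of order at most $M$. For $p\in X$, put
$$\ell_p(\theta)=\operatorname{dist}(\theta\cdot p,p).$$
This function of $\theta$ is even and subadditive.

**Lemma 1.** *For all $p\in X$ and $\theta\in\mathbb T$, we have $\operatorname{dist}(\theta,F)\le\ell_p(\theta)/4$.*

*Proof.* Write $p=Kv$, and choose $g\in K$ with $\ell_p(\theta)=|gv-\mathbf e(\theta)v|$. Choose $A\ni g$ as in $(*)$. Take an orthonormal basis $(e_j)$ of $A$-eigenvectors, with characters $\chi_j$. Consider the rational polytope
$$P=\Big\{q:\ q_j\ge0,\ \sum_jq_j=1,\ \sum_jq_j\,d\chi_j=0\Big\}.$$
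Since $v\in\mathcal M$, the vector $(|v_j|^2)_j$ belongs to $P$.

Let $q$ be a vertex of $P$. A sufficiently divisible multiple of $q$ is the exponent vector of an $A$-invariant monomial. Hence $u=\sum_{q_j>0}e_j$ is outside the null cone of $A$.

The $A$-invariants are spanned by monomials. By $(*)$, some invariant monomial $\prod x_j^{n_j}$ of degree $m$, with $1\le m\le M$, is therefore nonzero at $u$. The point $(n_j/m)_j$ lies in $P$, and its support is contained in that of the vertex $q$. It follows that $n_j=mq_j$.

Write $\chi_j(g)=\mathbf e(\theta+\eta_j)$ with $|\eta_j|\le\frac12$. Invariance of the monomial gives $m(\theta+\sum q_j\eta_j)=0$ in $\mathbb T$. Thus
$$\operatorname{dist}(\theta,F)\le\sum_jq_j|\eta_j|.$$
This holds at every vertex of $P$, and so on all of $P$. Since $|\mathbf e(\eta)-1|\ge4|\eta|$ for $|\eta|\le\frac12$, we obtain
$$\operatorname{dist}(\theta,F)\le\sum_j|v_j|^2|\eta_j|\le\Big(\sum_j|v_j|^2\eta_j^2\Big)^{1/2}\le\tfrac14|gv-\mathbf e(\theta)v|.\qquad\square$$

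For $\theta\in\mathbb T$, let $a(\theta)$ be a nearest point of $F$, breaking ties in a fixed direction. Write
$$\theta=a(\theta)+\delta(\theta),\qquad\delta(\theta)\in\mathbb R,\quad|\delta(\theta)|=\operatorname{dist}(\theta,F).$$
The rounding error $\delta$ is a bounded Borel function. By the choice of $k$,
$$\mathbf e(k\theta)=\mathbf e(k\delta(\theta)).\tag{1}$$

The next lemma says that the rounding error is exactly additive on approximate symmetries. Put $\varepsilon=1/(3M^2)$.

**Lemma 2.** *If $\ell_p(\theta_1)<\varepsilon$ and $\ell_p(\theta_2)<\varepsilon$, then $\delta(\theta_1-\theta_2)=\delta(\theta_1)-\delta(\theta_2)$.*

*Proof.* Put $a_j=a(\theta_j)$. Let $Q$ be the order of the subgroup of $\mathbb T$ generated by $a_1$ and $a_2$.

Suppose $Q\ge3M$. Then this subgroup contains a point $b\in[\frac1{3M},\frac2{3M}]$. Since $F$ misses $(0,\frac1M)$, we have $\operatorname{dist}(b,F)\ge\frac1{3M}$.

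Write $b=n_1a_1+n_2a_2$ with integers $|n_j|\le M/2$, and put $\theta=n_1\theta_1+n_2\theta_2$. Subadditivity gives $\ell_p(\theta)<M\varepsilon$. Applying Lemma 1 to $\theta_1$, $\theta_2$ and $\theta$ gives
$$\operatorname{dist}(b,F)\le\operatorname{dist}(b,\theta)+\operatorname{dist}(\theta,F)<\frac{M\varepsilon}4+\frac{M\varepsilon}4=\frac1{6M}.$$
This is a contradiction, so $Q<3M$.

By Lemma 1, the real number $\delta(\theta_1-\theta_2)-\delta(\theta_1)+\delta(\theta_2)$ has absolute value less than $\varepsilon$. Modulo $\mathbb Z$ it equals $a_1-a_2-a(\theta_1-\theta_2)$. It is therefore rational, with denominator at most $QM<1/\varepsilon$. Hence it is zero. $\square$

## 4. A lower bound for the degrees of subvarieties

Let $Z\subset Y$ be an irreducible closed subvariety of dimension $\nu\ge1$, with the metric restricted from $Y$.

### 4.1. The width is large

**Proposition 3.** $\mathrm{UR}_{2\nu-1}(Z)\ge1/(18M^2)$.

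*Proof.* Put $r=\varepsilon/6=1/(18M^2)$, and suppose the assertion fails. Then $Z$ has a finite open cover $\mathcal U=(U_j)$ such that $U_j$ lies in the open ball $B(z_j,r)$ and no $2\nu+1$ of the sets meet. We show that $c_1(\mathcal L|_Z)$ is represented by a Čech cocycle on $\mathcal U$.

*Trivializations.* Choose $p_j\in X$ above $z_j$, and let $B_j\subset X$ be the open ball $B(p_j,3r)$. Put $w_j(p)=\max\{0,3r-\operatorname{dist}(p,p_j)\}$. For $p\in B_j$, define
$$u_j(p)=-\frac{\int_{\mathbb T}w_j(\theta\cdot p)\,\delta(\theta)\,d\theta}{\int_{\mathbb T}w_j(\theta\cdot p)\,d\theta}.$$
The denominator is positive, and $u_j$ is continuous.

Suppose $p$ and $\eta\cdot p$ both lie in $B_j$. Then $\ell_p(\eta)<6r=\varepsilon$. Likewise $\ell_p(\theta)<\varepsilon$ whenever $w_j(\theta\cdot p)>0$. Substituting $\theta-\eta$ for $\theta$ in the formula for $u_j(\eta\cdot p)$ and applying Lemma 2 gives
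$$u_j(\eta\cdot p)=u_j(p)+\delta(\eta).\tag{2}$$

By (1) and (2), the vector
$$\tau_j(p)=\mathbf e(-ku_j(p))\,\Phi(p)$$
depends only on the image of $p\in B_j$ in $Y$. The map $X\to Y$ is open. Hence $\tau_j$ defines a continuous nowhere-zero section of the tautological bundle $\mathcal L^{-1}$ over $U_j$.

*Logarithms of the transition functions.* Suppose $j<l$ and $U_j\cap U_l\ne\varnothing$. Then $\operatorname{dist}(z_j,z_l)<2r$. Fix a real number $\alpha$ with $\operatorname{dist}(\alpha\cdot p_j,p_l)<2r$.

For $z\in U_j\cap U_l$, choose a lift $p\in B(p_j,r)$. Then $\alpha\cdot p\in B_l$, so we may set
$$g_{jl}(z)=k\big(\alpha+u_j(p)-u_l(\alpha\cdot p)\big)\in\mathbb R.$$
Replacing $p$ by another such lift $\eta\cdot p$ increases both $u$-terms by $\delta(\eta)$, by (2). Thus $g_{jl}$ is well defined, and it is continuous because $X\to Y$ is open. By construction, $\tau_l=\mathbf e(g_{jl})\tau_j$.

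*Conclusion.* The Čech coboundary of $(g_{jl})$ is a 2-cocycle on $\mathcal U$ with values in the constant sheaf $\mathbb Z$. Up to sign, it represents $c_1(\mathcal L|_Z)$. So this class lies in the image of the ring homomorphism
$$\check H^*(\mathcal U,\mathbb Z)\to H^*(Z,\mathbb Z).$$
No $2\nu+1$ members of $\mathcal U$ meet, so $\check H^{2\nu}(\mathcal U,\mathbb Z)=0$. Therefore $c_1(\mathcal L|_Z)^\nu=0$, contradicting $\mathcal L^\nu\cdot Z>0$. $\square$

### 4.2. The degree bounds the Hausdorff content

We need the Kähler structure on the strata of the quotient. This is standard (see [Sj]), but we include the local computation to fix the normalization.

**Lemma 4.** *Let $v\in\mathcal M$. For $w\in N_v$ near $v$, there is a smooth map $w\mapsto\kappa(w)\in Gw\cap\mathcal M$ such that*
$$\kappa(w)=w+O(|w-v|^2),\qquad|\kappa(w)|^2=|w|^2+O(|w-v|^4).$$

*Proof.* Choose a $K$-invariant inner product on $\mathfrak k$. Define $\mu:V\to\mathfrak k$ by $(\mu(w),\xi)=\langle i\xi w,w\rangle$, so that $\mathcal M=\mu^{-1}(0)$. Let $\mathfrak m$ be the space of $K_v$-fixed vectors in $\mathfrak k_v^\perp$.

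If $w\in V^{G_v}=V^{K_v}$, then $\mu(w)$ is fixed by $K_v$ and orthogonal to $\mathfrak k_v$. Also, $\exp(i\xi)$ preserves $V^{K_v}$ for $\xi\in\mathfrak m$. Hence we have a map
$$\Psi:\mathfrak m\times N_v\to\mathfrak m,\qquad\Psi(\xi,w)=\mu(\exp(i\xi)w).$$

At $(0,v)$, the derivative in $\xi$ has quadratic form $2|\xi v|^2$. This is positive definite on $\mathfrak m$, so that derivative is invertible. The derivative in $w$ vanishes, since $N_v\perp\mathfrak gv$.

The implicit function theorem gives a smooth solution $\xi(w)$ of $\Psi(\xi(w),w)=0$. Both $\xi(w)$ and $\mu(w)$ are $O(|w-v|^2)$. Put $\kappa(w)=\exp(i\xi(w))w$. The first estimate is immediate. The second follows from
$$|\exp(i\xi)w|^2=|w|^2+2(\mu(w),\xi)+O(|\xi|^2).\qquad\square$$

**Proposition 5.** $\mathrm{HC}_{2\nu}(Z)\le\deg Z$.

*Proof.* Give $\mathcal L^{-1}$ the Hermitian metric defined by $\|\Phi(v)\|=|v|^k$ for $v\in\mathcal M\setminus\{0\}$. This metric is continuous, because the Euclidean norm of $\Phi$ is a positive continuous $\mathbb T$-invariant function on $X$.

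Using generic smoothness and Noetherian induction, partition $Z$ into finitely many smooth irreducible locally closed subvarieties $Z_0,Z_1,\dots$ with the following properties:

- $Z_0$ is open and dense in $Z$;
- the punctured cone in $V/\!/G$ over each $Z_j$ is smooth, lies in one Luna stratum, and maps submersively onto $Z_j$.

Fix $z_0\in Z_j$ and a unit vector $v\in\mathcal M$ above it. The cone has a local holomorphic section through $\Pi(v)$. By (Q2), it has the form $z\mapsto\Pi(w(z))$, where $w$ is holomorphic with values in $N_v$ and $w(z_0)=v$.

Dividing $w(z)$ by $\langle w(z),v\rangle$, we may assume $w(z)-v\perp v$. In coordinates centred at $z_0$, write
$$w(z)=v+\Lambda z+O(|z|^2).$$
The linear map $\Lambda$ is injective, since $z\mapsto[\Phi(w(z))]$ is the inclusion of $Z_j$ in projective space.

By Lemma 4, the metric on $\mathcal L$ is smooth on $Z_j$. Its first Chern form there is $k\omega/\pi$, where
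$$\omega=\tfrac i2\,\partial\bar\partial\log|\kappa(w(z))|^2.$$
The same lemma gives
$$\log|\kappa(w(z))|^2=|\Lambda z|^2+O(|z|^3),\qquad\frac{\kappa(w(z))}{|\kappa(w(z))|}=v+\Lambda z+O(|z|^2).$$

The first expansion shows that $\omega$ is a Kähler form whose Riemannian norm at $z_0$ is $|\Lambda\,\cdot\,|$. The second shows that
$$\operatorname{dist}(z,z_0)\le|\Lambda z|+O(|z|^2).$$
These statements hold at every point of $Z_j$. Along any $C^1$ path $\gamma$ in $Z_j$, the continuous function $t\mapsto\operatorname{dist}(\gamma(0),\gamma(t))$ therefore has upper Dini derivative at most $|\gamma'(t)|_\omega$ everywhere. Hence $\operatorname{dist}$ is at most the Riemannian distance on $Z_j$.

In particular, each $Z_j$ with $j\ne0$ has $2\nu$-dimensional content zero. On $Z_0$, Riemannian volume equals spherical Hausdorff measure. Since the unit ball of $\mathbb R^{2\nu}$ has volume $\pi^\nu/\nu!$, we get
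$$\mathrm{HC}_{2\nu}(Z)\le\frac{\nu!}{\pi^\nu}\operatorname{vol}(Z_0)=\int_{Z_0}(\omega/\pi)^\nu.\tag{3}$$

Take a resolution $\tilde Z\to Z$ that is an isomorphism over $Z_0$. The local weights of the pulled-back metric on $\mathcal L$ are continuous, and they are plurisubharmonic off a proper analytic subset. They are therefore plurisubharmonic everywhere.

Their Bedford–Taylor Monge–Ampère measure is a positive measure on $\tilde Z$ of total mass $\mathcal L^\nu\cdot Z$. On $Z_0$ it equals $(k\omega/\pi)^\nu$. So the right side of (3) is at most $k^{-\nu}(\mathcal L^\nu\cdot Z)=\deg Z$. $\square$

Propositions 3 and 5, together with (Q3), give
$$\frac1{18M^2}\le8\nu\,(\deg Z)^{1/(2\nu)}.$$
We have proved the following.

**Theorem 6.** *Under $(*)$, every irreducible closed subvariety $Z\subset\operatorname{Proj}R$ of dimension $\nu\ge1$ satisfies*
$$\deg Z\ge(144\,\nu M^2)^{-2\nu}.$$

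## 5. Proof of Theorem A

### 5.1. The null cone

Let $x\in V$ lie outside the null cone. We must find a homogeneous invariant of small positive degree that is nonzero at $x$. By (Q1) and rescaling, we may assume that $x\in\mathcal M$ and $|x|=1$.

**Step 1: the divisor.** Add two trivial summands:
$$V'=V\oplus\mathbb C^2,\qquad S=\mathbb C[V']^G=R[t_1,t_2],\qquad Y'=\operatorname{Proj}S.$$
Condition $(*)$ holds for $V'$ with the same $M$. The variety $Y'$ is normal of dimension $s+1$.

The set $\{t_1=t_2=0\}$ has codimension two in $Y'$. On its complement, $\mathcal O(1)$ is a line bundle and $\mathcal O(j)=\mathcal O(1)^{\otimes j}$. Let $L$ be the Weil divisor on $Y'$ obtained by closing up the divisor of $t_1$. By normality,
$$H^0(Y',\mathcal O(jL))=\big(S[t_1^{-1}]\cap S[t_2^{-1}]\big)_j=S_j.$$

The zero set of a nonzero $f\in S_j$ has pure codimension one, so it is the support of the corresponding divisor in $|jL|$. The divisor $L$ is $\mathbb Q$-Cartier and ample, and $L^\nu\cdot Z=\deg Z$ for every $\nu$-dimensional subvariety $Z$.

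**Step 2: the local index.** Let $y\in Y'$ be the image of $x'=(x,0,0)$. Let $m$ be the greatest common divisor of the positive degrees of homogeneous elements of $S$ that are nonzero at $x'$.

All invariants agree on $x'$ and $\mathbf e(1/m)x'$. By (Q1), these vectors lie in the same $K$-orbit. Lemma 1 then gives $1/m\in F$, so $m\le M$.

If $f\in S_j$ is nonzero at $x'$, then $jL$ is linearly equivalent to a divisor missing $y$. Hence $jL$ is Cartier at $y$. The integers $j$ for which $jL$ is Cartier at $y$ form a group, so $mL$ is Cartier at $y$.

**Step 3: an isolated singularity.** Put
$$b_\nu=(144\nu M^2)^2,\qquad b=\sum_{\nu=1}^{s+1}\nu b_\nu=5184\,(s+1)^2(s+2)^2M^4.$$
Let $j$ be the least multiple of $m$ exceeding $b$. Since $(s+1)(s+2)\le6s^2$,
$$j\le b+M\le Cs^4M^4.$$

Choose $\Delta$ on $Y'$ by (Q4). Put $c_\nu=b/b_\nu$, so that $\sum\nu/c_\nu=1$. Theorem 6, applied to $V'$, gives
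$$(jL)^\nu\cdot Z\ge(j/b_\nu)^\nu>c_\nu^\nu$$
for every irreducible subvariety $Z$ of dimension $\nu\ge1$. By (Q5), there is an effective $\Gamma\equiv jL$ such that $y$ is isolated in the non-klt locus of $(Y',\Delta+\Gamma)$.

**Step 4: lifting a section.** We give the vanishing argument in full, because $jL$ is only known to be Cartier near $y$. The $\mathbb Q$-divisor
$$H=jL-(K_{Y'}+\Delta+\Gamma)\equiv-(K_{Y'}+\Delta)$$
is ample. Let $\varphi:W\to Y'$ be a log resolution of $(Y',\Delta+\Gamma+L)$, with $\varphi_*K_W=K_{Y'}$. Put
$$E=K_W+\lceil\varphi^*H\rceil,\qquad\mathcal F=\varphi_*\mathcal O_W(E).$$
Kawamata–Viehweg vanishing gives $H^1(W,\mathcal O(E))=0$. The Leray spectral sequence then gives $H^1(Y',\mathcal F)=0$.

Since $\varphi_*E=jL-\lfloor\Delta+\Gamma\rfloor$, we have $\mathcal F\subset\mathcal O(jL)$. Let $\mathcal Q$ be the quotient sheaf. By the vanishing just proved, $S_j\to H^0(Y',\mathcal Q)$ is surjective.

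Near $y$, the projection formula identifies $\mathcal F$ with $\mathcal J\otimes\mathcal O(jL)$, where $\mathcal J$ is the multiplier ideal of $(Y',\Delta+\Gamma)$. Thus $y$ is an isolated point of the support of $\mathcal Q$. It follows that $H^0(Y',\mathcal Q)$ surjects onto the fibre of $\mathcal O(jL)$ at $y$.

Consequently some $f\in S_j$ satisfies $f(x,0,0)\ne0$. The polynomial $f(\,\cdot\,,0,0)\in R_j$ is the required invariant. This proves $\sigma(G,V)\le Cs^4M^4$.

### 5.2. Generators

**Proposition 7.** $\beta(G,V)\le s\,\sigma(G,V)$.

*Proof.* Write $\sigma=\sigma(G,V)$. Let $f_1,\dots,f_h$ be a homogeneous basis of the invariants of degrees $1,\dots,\sigma$. Let $I$ be the ideal they generate in $\mathbb C[V]$, and let $\mathcal O$ be the local ring of $V$ at $0$.

The local ring of $R$ at the origin has dimension $s$ and infinite residue field. So the ideal generated there by the $f_l$ has a reduction with $s$ generators. This extends to a reduction $J$ of $I\mathcal O$. By (Q6),
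$$\overline{I^s\mathcal O}=\overline{J^s}\subset J\subset I\mathcal O.\tag{4}$$

Let $f\in R$ be homogeneous of degree $D>s\sigma$. The $f_l$ define the null cone, so by Hilbert's theorem $R$ is finite over $\mathbb C[f_1,\dots,f_h]$. Hence $f$ satisfies an equation
$$f^n+a_1f^{n-1}+\dots+a_n=0,$$
where $a_j\in\mathbb C[f_1,\dots,f_h]$ is homogeneous of degree $jD$. A monomial in the $f_l$ of this degree has at least $js$ factors, so $a_j\in(I^s)^j$. Thus $f$ is integral over $I^s$.

By (4), $f\in I\mathcal O$. Since $I$ is homogeneous, $f\in I$. Applying the Reynolds operator gives $f=\sum g_lf_l$, with homogeneous invariants $g_l$ of degree less than $D$. So no generator of degree $D$ is needed. $\square$

This completes the proof of Theorem A.

## 6. Applications and lower bounds

The following estimate for tori is standard; compare [W].

**Lemma 8.** *Let $T$ be a torus with character group $\mathbb Z^n/\langle u_1,\dots,u_c\rangle$, where the $u_l$ are linearly independent. Suppose the weights of $V$ have representatives of Euclidean norm at most $a\ge1$. Then*
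$$\sigma(T,V)\le(n+1)\,a^n\prod_l|u_l|.$$

*Proof.* Let $x$ lie outside the null cone. Choose a minimal set $\Sigma$ of weights of $x$ whose convex hull contains $0$. These weights satisfy a unique linear relation up to scale, and its coefficients can be taken positive.

Form the integer matrix whose columns are the representatives of $\Sigma$ and the $u_l$. Its kernel is one-dimensional, so $|\Sigma|\le n+1$. By Cramer's rule and Hadamard's inequality, the kernel contains an integer vector whose $\Sigma$-coordinates are positive and at most $a^{|\Sigma|-1}\prod|u_l|$. These coordinates are the exponents of an invariant monomial that is nonzero at $x$. $\square$

### Proof of Corollary B

(1) Every element of a connected compact group lies in a maximal torus, and all maximal tori are conjugate. So $(*)$ holds with $M=\sigma(T,V)$. Apply Theorem A, and then Lemma 8 with $c=0$.

(2) We adjoin a fixed tensor whose stabilizer is the smaller group, as in the reductions of [LW] and [DM1]. Write $V=W\oplus\mathfrak g$, where $W$ still contains a copy of $\mathfrak g$. Then $\sigma(T,W)=\sigma(T,V)$, because this number depends only on the set of weights.

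Choose a regular element $h\in\operatorname{Lie}T$. Its orbit is closed and its stabilizer is $T$. Pullback along $w\mapsto(w,h)$ is therefore a surjection
$$\mathbb C[V]^G\twoheadrightarrow\mathbb C[W\times Gh]^G\cong\mathbb C[W]^T,$$
and it does not increase degrees. Hence $\mathbb C[W]^T$ is finite over its subalgebra generated in degree at most $\sigma(G,V)$. This says that $\sigma(T,W)\le\sigma(G,V)$.

(3) For $g\in G$, take $A=\langle g\rangle$. In an eigenbasis, each coordinate has an invariant power of exponent at most $M$. These powers define the null cone, so $(*)$ holds. $\square$

### Proof of Theorem C

**Upper bounds.** Let $G$ be a product of groups $\mathrm{GL}_{n_l}$ or $\mathrm{SL}_{n_l}$, and put $\bar n=\sum n_l$. Let $V$ be a subrepresentation of a direct sum of tensor products, each with at most $d$ standard or dual factors.

Lemma 8 applies with $a=d$, with one vector $u_l$ of norm $\sqrt{n_l}$ for each special linear factor. Corollary B(1) gives
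$$\beta(G,V)\le C(\dim V)^5(\bar n+1)^4\Big(\prod_ln_l\Big)^2d^{4\bar n}.\tag{5}$$
This proves the upper bounds in (1) and (2). The bound in (1) is $d^{O(n)}$ uniformly, because $N\le(d+1)^n$.

For (3), the group $(\mathrm{GL}_D)^m$ acts on $U^{\oplus p}$, where $U=\operatorname{End}(\mathbb C^D)^{\otimes m}$ and $p$ is the physical dimension. By Weyl's polarization theorem, it suffices to bound $\beta$ for $p\le\dim U=D^{2m}$. Then (5), with $d=2m$ and $\bar n=mD$, gives $\beta\le e^{O(mD\log m)}$.

Gauge equivalence means that the orbit closures intersect. Inequivalent tensors are therefore separated by a homogeneous invariant of degree at most $\beta$. The invariants of degree $j$ are spanned by complete contractions of $j$ tensors [LW, A+]. These contractions are the coefficients of the PEPS states on graphs with $j$ vertices. This proves (3).

**Lower bound for forms.** We use the classical constraint that a stabilizer places on the degrees of invariants; compare [BI]. Consider
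$$f=x_1^d+x_1x_2^{d-1}+x_2x_3^{d-1}+\dots+x_{n-1}x_n^{d-1}.$$

This form is nonsingular. Indeed, suppose all its partial derivatives vanish at a point. The equations $x_l\partial_lf=0$, taken for $l=n,\dots,1$, show that each monomial of $f$ vanishes there. In particular $x_1=0$. The equations $\partial_lf=0$, taken for $l=1,\dots,n-1$, then give $x_2=\dots=x_n=0$. So the discriminant of $f$ is nonzero, and $f$ lies outside the null cone.

Let $\zeta$ be a primitive root of unity of order $q=(d-1)^{n-1}$. The substitution
$$g:\ x_l\mapsto\zeta^{(1-d)^{n-l}}x_l$$
fixes $f$. Its determinant is $\zeta$ raised to an exponent congruent to $1$ modulo $d-1$, so $\det g$ has order $q$.

Let $P$ be a homogeneous invariant of degree $j>0$ with $P(f)\ne0$. Then $jd/n$ is an integer, and
$$P(f)=P(f\circ g)=(\det g)^{jd/n}P(f).$$
Hence $q$ divides $jd$. Since $q$ and $d$ are coprime, $q$ divides $j$. This proves $\sigma\ge(d-1)^{n-1}$.

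**Lower bound for tensors.** Regard $f$ as a symmetric tensor. Its $\mathrm{SL}_n$-orbit closure contains a nonzero Kempf–Ness vector $v$. For $\xi\in\mathfrak{sl}_n$, let $\xi^{(l)}$ denote the action on the $l$-th tensor factor. By symmetry,
$$\langle\xi^{(l)}v,v\rangle=\tfrac1d\langle\xi v,v\rangle=0.$$
So $v$ is also a Kempf–Ness vector for $(\mathrm{SL}_n)^d$, and $f$ lies outside the null cone of that group.

Any homogeneous $(\mathrm{SL}_n)^d$-invariant that is nonzero at $f$ restricts to an invariant of forms that is nonzero at $f$. Its degree is therefore divisible by $(d-1)^{n-1}$. This proves the lower bound in (2). $\square$
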